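\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,latexsym}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\def\proof{\noindent{\bf Proof.\ }}
\def\qed{~\hbox{$\Box$}\medskip}
\def\C{{\bf C}}
\def\R{{\bf R}}
\def\Q{{\bf Q}}
\def\bG{{\bf G}}
\def\bM{{\bf M}}
\def\cA{{\mathcal A}}
\def\cI{{\mathcal I}}
\def\Ab{\overline{A}}
\def\Zb{\overline{Z}}
\def\reg{{\rm reg}}
\def\fg{{\mathfrak g}}
\def\fk{{\mathfrak k}}
\def\fp{{\mathfrak p}}
\def\fm{{\mathfrak m}}
\def\fn{{\mathfrak n}}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{\bf Schubert expansions of subvarieties of $\cA_g$\\
and non-effectivity of the $\lambda$-classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Applying the Ax--Schanuel theorem to translates of Schubert varieties, we
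prove that all coefficients in the Schubert expansion of a Hodge generic
subvariety of $\cA_g$ are strictly positive. It follows that for
$3\le i\le g-2$ no positive multiple of the Chern class $\lambda_i$ of the
Hodge bundle is the class of an effective cycle over $\C$, although such a
cycle exists in every positive characteristic.
\end{abstract}

\section{Introduction}

Much of our knowledge of cycles on the moduli space $\cA_g$ of principally
polarized abelian varieties\footnote{Varieties are complex and subvarieties
are closed and irreducible, unless we say otherwise.} is expressed through
the Chern classes $\lambda_1,\ldots,\lambda_g$ of the {\it Hodge bundle}
(cf. \cite{Mu}, \cite{G}, \cite{CMOP}). In characteristic $p$, each of them
has an effective multiple. Indeed, by work of Ekedahl and van der Geer
\cite{G}, \cite{EG2}, the locus of abelian varieties of $p$-rank at most
$g-i$ has the class
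\begin{equation}\label{prank}
(p-1)(p^2-1)\cdots(p^i-1)\,\lambda_i\,.
\end{equation}
This raises the question whether the $\lambda_i$ have effective multiples
in characteristic zero. Over $\C$ they are nef, and they are limits of
effective classes. So the question cannot be answered in the negative by
a non-strict inequality.

We prove that the answer is negative for all $3\le i\le g-2$, already in
the cohomology of the open moduli space (Theorem \ref{Tlambda}). This comes
from a {\it strict} positivity theorem. Fulton and Lazarsfeld \cite{FL}
showed that the Schur classes of an ample bundle are positive on all
subvarieties. The Hodge bundle is not ample, and some of its Schur classes
vanish identically. We show that all the others, and more generally all
Schubert classes of the Lagrangian Grassmannian, are positive on every
{\it Hodge generic} subvariety. The underlying statement on differential
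forms holds on any Shimura variety with $\Q$-simple adjoint group
(Theorem \ref{Tpos}).

The question was understood before at the two ends of the range. Modular
forms give effective multiples of $\lambda_1$ and of
$\lambda_2=\lambda_1^2/2$. The class $\lambda_g$ vanishes rationally on
$\cA_g$; its boundary representatives were studied by Ekedahl and van der
Geer \cite{EG1}. Keel and Sadun \cite{KS} showed that for $g\ge 3$ the
complete locus of $p$-rank zero has no complex analogue, by analysing the
pointwise vanishing of the top Chern form. Grushevsky, Mondello, Salvati
Manni and Tsimerman \cite{GMST} used the Ax--Schanuel theorem to prove that
a compact Hodge generic subvariety has dimension at most $g-1$. These two
papers are the closest to ours. The use of Ax--Schanuel to obtain
transversality is known from work on Betti maps \cite{ACZ} and on likely
intersections \cite{ES}, \cite{KU}, and related invariant forms appear in
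\cite{TT}.

The one class on $\cA_g$ which we leave undecided is $\lambda_{g-1}$. The
last section explains why the method stops there.

\section{Invariant forms and the Hodge bundle}\label{forms}

Let $(\bG,D)$ be a connected Shimura datum, with $\bG$ adjoint and
$\Q$-simple. Let $\Gamma\subset\bG(\Q)^+$ be a torsion free arithmetic
subgroup, and set
$$
\pi: D\to S=\Gamma\backslash D\,,\qquad N=\dim S\,.
$$
The domain $D$ is open in its {\it compact dual} $Y=G/P$, where
$G=\bG(\C)$ and $P$ is the stabilizer of a base point $o\in D$. Let $K$ be
the stabilizer of $o$ in $\bG(\R)^+$, and let $U\subset G$ be the dual
compact form, so that $Y=U/K$. The complexification $K_\C$ is a Levi
subgroup of $P$, and the unipotent radical of $P$ acts trivially on $T_oY$.

Since $Y$ is a compact symmetric space, the algebra of $U$-invariant real
forms on $Y$ is identified with $H^\bullet(Y,\R)$. These forms are
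determined by their values at $o$, which are $K$-invariant. For
$\gamma\in H^{2d}(Y,\R)$ we denote by $\omega_\gamma$ the
$\bG(\R)^+$-invariant $(d,d)$-form on $D$ which agrees at $o$ with the
$U$-invariant representative of $\gamma$. We use the same symbol for the
induced form on $S$.

\medskip

Our main case is the {\it Siegel case}. Here $g\ge 2$, $\bG=PGSp_{2g}$,
$N=g(g+1)/2$, and $Y$ is the Lagrangian Grassmannian, with tautological
subbundle $R$. We fix a level $n\ge 3$ and write $A$ for the corresponding
variety $S$. It is a finite cover of $\cA_g$. We choose a smooth projective
toroidal compactification $\Ab$ with simple normal crossing boundary, lying
over a toroidal compactification of $\cA_g$. The Hodge bundle $E$ extends
canonically to $\Ab$ \cite{FC}, and $\lambda_i=c_i(E)$.

The pullback of $E$ to $D$ is $R|_D$. At the point $o$, the curvature of
the Hodge metric is the negative of the curvature of the $U$-invariant
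metric of $R$. Hence the Chern forms of $E$ are the forms
$\omega_{c_i(R^*)}$. The classes $c_i(R^*)$ generate $H^\bullet(Y,\R)$.
We need the following consequence of Mumford's theory of good metrics.

\begin{theorem}\label{TMu}{\rm (\cite[\S\S 1, 3]{Mu}; see also
\cite[\S 5]{Kol})} There is a ring homomorphism
$$
H^\bullet(Y,\R)\to H^\bullet(\Ab,\R)\,,\qquad \gamma\mapsto\gamma(E)\,,
$$
sending $c_i(R^*)$ to $\lambda_i$. If $Z\subset A$ is a subvariety of
dimension $d$ with closure $\Zb\subset\Ab$, and $\gamma\in H^{2d}(Y,\R)$,
then
\begin{equation}\label{integral}
\int_{\Zb}\gamma(E)=\int_{Z_\reg}\omega_\gamma\,.
\end{equation}
In particular, $\int_{\Ab}\gamma(E)=\kappa\int_Y\gamma$ for a constant
$\kappa>0$.
\end{theorem}
(For Eq.~(\ref{integral}), the theory is applied to the pullback of $E$ to
a resolution of $\Zb$ with normal crossing boundary.)

\section{Schubert expansions}

In this section we are in the Siegel case. We identify a {\it strict
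partition} $I$ having parts at most $g$ with a subset of $\{1,\ldots,g\}$.
Let $|I|$ be the sum of its parts and $I^\vee$ the complementary subset.
The classes $\sigma_I\in H^{2|I|}(Y,\R)$ of the Schubert varieties form a
basis. We refer to \cite[\S 6]{P} for the following facts. We have
$\sigma_i=c_i(R^*)$, and for $|I|=|J|$,
\begin{equation}\label{duality}
\int_Y\sigma_I\,\sigma_{J^\vee}=\delta_{IJ}\,.
\end{equation}
If $g\notin I$, then $\sigma_g\sigma_I=\sigma_{I\cup\{g\}}$. Finally,
$\sigma_1\sigma_I$ is a positive combination of the $\sigma_J$, where $J$
is obtained by adding one box to $I$.

We write $Q_I=\sigma_I(E)$. Thus $Q_i=\lambda_i$, and for $i>j$,
$$
Q_{ij}=\lambda_i\lambda_j+2\sum_{k=1}^j(-1)^k\lambda_{i+k}\lambda_{j-k}\,.
$$
For a subvariety $Z\subset A$ of codimension $c$, and $|I|=c$, we set
\begin{equation}\label{alpha}
\alpha_I(Z):=\frac1\kappa\int_{\Zb}Q_{I^\vee}\,,
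\end{equation}
and we extend $\alpha_I$ linearly to cycles with real coefficients. We call
$$
\sum_{|I|=c}\alpha_I(Z)\,Q_I
$$
the {\it Schubert expansion} of $Z$. By Eq.~(\ref{duality}), this is the
tautological projection of $[\Zb]$ in the sense of \cite{Fa}, \cite{CMOP}.

In low codimension, the expansion depends only on the class of $Z$ in the
open variety $A$. This is a cohomological form of the $\lambda_g$-pairing
of \cite{CMOP}.

\begin{lemma}\label{Lopen}
Let $Z$ be a cycle of codimension $c\le g-1$ on $A$. If
$[Z]=\sum_{|I|=c}a_IQ_I$ in $H^{2c}(A,\R)$, then $a_I=\alpha_I(Z)$ for
every $I$.
\end{lemma}
\proof
The class $\beta=[\Zb]-\sum a_IQ_I$ on $\Ab$ restricts to zero on $A$. By
\cite[Corollaire 8.2.8]{D}, it is a sum of Gysin images of classes on the
components of the boundary. The class $\lambda_g$ restricts to zero on
these components \cite[Theorem 1]{CMOP}, so $\lambda_g\beta=0$. Since
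$|I|<g$, we have $g\in I^\vee$, and $Q_{I^\vee}$ is a multiple of
$\lambda_g$. Therefore
$$
0=\int_{\Ab}\beta\,Q_{I^\vee}=\kappa\,(\alpha_I(Z)-a_I)\,,
$$
by Theorem \ref{TMu} and Eq.~(\ref{duality}).
\qed

\section{Weakly special subvarieties}

We return to an arbitrary $S$ as in Section \ref{forms}, and recall some
terminology (cf. \cite{Mo}, \cite{MPT}). A {\it special subvariety} of $S$
is the image of $D_\bM$, where $(\bM,D_\bM)$ is a connected Shimura
subdatum. A decomposition $\bM^{\rm ad}=\bM_1\times\bM_2$ over $\Q$, with
possibly trivial factors, induces a decomposition $D_\bM=D_1\times D_2$.
The images of the sets $D_1\times\{x_2\}$ are the {\it weakly special
subvarieties}.

A point is {\it Hodge generic} if its Mumford--Tate group is $\bG$. The
other points form a countable union of proper special subvarieties. A
subvariety is {\it Hodge generic} if it contains a Hodge generic point. By
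Baire's theorem, such points are then dense in it for the classical
topology.

A weakly special subvariety through a Hodge generic point has $\bM=\bG$.
As $\bG$ is $\Q$-simple, we obtain:
\begin{equation}\label{simple}
\begin{array}{c}
\hbox{\it a weakly special subvariety containing a Hodge generic point}\\
\hbox{\it is either a point or the whole of $S$.}
\end{array}
\end{equation}

Our main tool is the Ax--Schanuel theorem of Mok, Pila and Tsimerman. In
its statement, an algebraic subvariety of $D\times S$ means an irreducible
analytic component of the intersection of $D\times S$ with a subvariety of
$Y\times S$.

\begin{theorem}\label{TAS}{\rm (\cite[Theorem 1.1]{MPT})}
Let $W\subset D\times S$ be an algebraic subvariety, and let $C$ be an
irreducible component of the intersection of $W$ with the graph of $\pi$.
If
$$
\dim C>\dim W-N\,,
$$
then the projection of $C$ to $S$ lies in a proper weakly special
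subvariety.
\end{theorem}

We also need a lower bound for the codimension of special subvarieties in
the Siegel case. The bound is known; we include a short proof.

\begin{lemma}\label{Lcodim}
Every subvariety of $A$ of codimension at most $g-2$ is Hodge generic.
\end{lemma}
\proof
A subvariety which is not Hodge generic lies in a proper special
subvariety $\pi(D_\bM)$. Let $c\ge 1$ be the codimension of $D_\bM$ in $D$.
We must show that $c\ge g-1$.

We may take $o\in D_\bM$. Let
$$
\fg={\mathfrak{sp}}_{2g}(\R)=\fk\oplus\fp\,,\qquad
\fk={\mathfrak u}(g)\,,\qquad \fp\simeq\Sym^2\C^g
$$
be the Cartan decomposition at $o$. The Lie algebra $\fm$ of $\bM(\R)$
contains the centre of $\fk$, which defines the Hodge structure. So $\fm$
is stable under the Cartan involution, and $\fg=\fm\oplus\fn$, where $\fn$
is the orthogonal of $\fm$ for the Killing form. We have
$[\fn,\fm]\subset\fn$. The spaces $\fm\cap\fp=T_oD_\bM$ and $\fn\cap\fp$
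are complementary complex subspaces of $\fp$, and the second has
dimension $c$.

If $\fk\subset\fm$, then $c=N$, because $\fp$ is an irreducible
$\fk$-module. Otherwise, choose $0\ne\xi\in\fn\cap\fk$. The complex linear
endomorphism ${\rm ad}\,\xi$ of $\fp$ maps $\fm\cap\fp$, of codimension
$c$, into $\fn\cap\fp$, of dimension $c$. Hence its rank is at most $2c$.

Let $\sqrt{-1}\,a_1,\ldots,\sqrt{-1}\,a_g$ be the eigenvalues of $\xi$.
The rank in question is the number of pairs $j\le k$ with $a_j+a_k\ne 0$.
Since $\xi$ is orthogonal to the centre of $\fk$, we have $\sum a_j=0$,
and we may assume $a_1>0>a_2$. The pairs $(1,1)$ and $(2,2)$ contribute.
For each $k\ge 3$, the number $a_k$ equals at most one of $-a_1,-a_2,0$, so
at least two of the pairs $(1,k)$, $(2,k)$, $(k,k)$ contribute. Thus
$2c\ge 2+2(g-2)$.
\qed

\section{Main result}

We first interpret the vanishing of an invariant form as a failure of
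transversality. For Schubert varieties, this description goes back to
Kostant \cite{Kos}; see also Bryant \cite{B}.

\begin{lemma}\label{Ltrans}
Let $V\subset Y$ be a subvariety of codimension $d$, let $z\in D$, and let
$\Pi\subset T_zD$ be a complex subspace of dimension $d$. Then
$\omega_{[V]}|_\Pi\ge 0$. If equality holds, then
$$
\Pi\cap T_z(hV)\ne 0
$$
for every $h\in G$ such that $z\in hV_\reg$.
\end{lemma}
\proof
Using the action of $\bG(\R)^+\subset G$, we may assume that $z=o$. Fix a
$U$-invariant K\"ahler metric of volume $1$ on $Y$. For $x\in V_\reg$, the
set
$$
U_x=\{k\in U:\ kx=o\}
$$
is a coset of $K$, and carries an invariant probability measure $dk$. For
$k\in U_x$, let $\nu_{x,k}$ be the pullback to $T_oY$ of the volume element
of the quotient $T_oY/T_o(kV)$. Its restriction to $\Pi$ is nonnegative,
and is zero exactly when $\Pi\cap T_o(kV)\ne 0$. Set
$$
\nu=\int_{V_\reg}\int_{U_x}\nu_{x,k}\;dk\;dx\,,
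$$
where $dx$ is the induced volume form on $V_\reg$. This covector is
$K$-invariant, so it extends to a $U$-invariant form on $Y$.

Let $\beta$ be a $U$-invariant form of degree $2(N-d)$. The ratio of
$\nu_{x,k}\wedge\beta_o$ to the volume element of $T_oY$ equals the ratio
of $\beta|_{T_o(kV)}$ to the volume element of $T_o(kV)$. By invariance,
this is the ratio of $\beta|_{T_xV}$ to $dx$. Integrating, we get
$$
\int_Y\nu\wedge\beta=\int_V\beta\,.
$$
So $\nu$ is the invariant representative of $[V]$, and it agrees with
$\omega_{[V]}$ at $o$. This proves the inequality.

Suppose that equality holds. The integrand is continuous and nonnegative
on $\Pi$, so $\Pi\cap T_o(kV)\ne 0$ for all $x\in V_\reg$ and $k\in U_x$.
Now let $hx=o$ with $h\in G$ and $x\in V_\reg$. Choose $k\in U_x$; then
$hk^{-1}\in P$. The set
$$
\{\,b\in P:\ \Pi\cap b\cdot T_o(kV)\ne 0\,\}
$$
is Zariski closed and contains $K$. Since $P$ acts on $T_oY$ through
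$K_\C$, in which $K$ is Zariski dense, this set is all of $P$. Taking
$b=hk^{-1}$ gives the assertion.
\qed

We can now prove the positivity theorem.

\begin{theorem}\label{Tpos}
Let $Z\subset S$ be a Hodge generic subvariety of dimension $d$, and let
$\gamma\in H^{2d}(Y,\R)$ be the class of a nonzero effective cycle. Then
$\omega_\gamma|_{Z_\reg}$ is nonnegative and not identically zero. In the
Siegel case,
$$
\int_{\Zb}\gamma(E)>0\,,
$$
and all the coefficients $\alpha_I(Z)$ of the Schubert expansion of $Z$
are strictly positive.
\end{theorem}
\proof
We may assume that $d\ge 1$ and that $\gamma=[V]$ for a subvariety
$V\subset Y$ of codimension $d$. Nonnegativity follows from Lemma
\ref{Ltrans}. Suppose that $\omega_\gamma$ vanishes identically on
$Z_\reg$.

Let $M\subset D$ be a complex submanifold which $\pi$ maps isomorphically
onto a nonempty open subset of $Z_\reg$. Consider the incidence set
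$$
\cI=\{(z,h)\in M\times G:\ h^{-1}z\in V_\reg\}\,.
$$
For each fixed $z$, the map $h\mapsto h^{-1}z$ is a surjective submersion
onto $Y$. Hence $\cI$ is a complex manifold, and its projection to $M$ is
a surjective submersion. Let $q:\cI\to G$ be the other projection. The
kernel of $dq$ at $(z,h)$ is
$$
T_zM\cap T_z(hV)\,,
$$
which is nonzero at every point of $\cI$ by Lemma \ref{Ltrans}.

Let $\cI^\circ\subset\cI$ be the nonempty open set where the rank of $dq$
is maximal. By the constant rank theorem, the nonempty fibres of
$q|_{\cI^\circ}$ are manifolds of positive dimension. The image of
$\cI^\circ$ in $M$ is open. We can therefore choose $(z,h)\in\cI^\circ$
such that $\pi(z)$ is Hodge generic. Then $M\cap hV_\reg$ contains a
connected complex manifold $F$ of positive dimension through $z$.

Let $W$ be the irreducible component of $(hV\cap D)\times Z$ through the
smooth point $(z,\pi(z))$. It is an algebraic subvariety of $D\times S$,
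and
$$
\dim W=(N-d)+d=N\,.
$$
The graph of $\pi|_F$ lies in a component $C$ of the intersection of $W$
with the graph of $\pi$, and $\dim C\ge 1>\dim W-N$. By Theorem \ref{TAS},
the set $\pi(F)$ lies in a proper weakly special subvariety. This
subvariety has positive dimension and contains the Hodge generic point
$\pi(z)$, which contradicts (\ref{simple}).

The statements in the Siegel case follow from Eqs.~(\ref{integral}) and
(\ref{alpha}).
\qed

The answer to the question of the Introduction is

\begin{theorem}\label{Tlambda}
Let $c\le g-2$. If $\sum_{|I|=c}a_IQ_I$ is the class in $H^{2c}(A,\R)$ of a
nonzero effective cycle with real coefficients, then $a_I>0$ for every $I$.

In particular, for $3\le i\le g-2$, the class $\lambda_i$ is not the class
of an effective cycle with real coefficients.
\end{theorem}
\proof
Let $Z=\sum m_jZ_j$, with $m_j>0$, be such a cycle. By Lemma \ref{Lcodim},
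every $Z_j$ is Hodge generic. By Lemma \ref{Lopen} and Theorem \ref{Tpos},
$$
a_I=\sum_j m_j\,\alpha_I(Z_j)>0\,.
$$
Suppose now that an effective cycle $Z$ has the class $\lambda_i=Q_i$. By
Lemma \ref{Lopen} we have $\alpha_{\{i\}}(Z)=1$, so $Z\ne 0$. For $i\ge 3$,
the set $\{i-1,1\}$ is another strict partition of $i$, and its coefficient
is zero. This is a contradiction.
\qed

By pullback to $A$, the same conclusion holds on $\cA_g$ and on its
toroidal compactifications, both in cohomology and in Chow groups. For
Chow groups it extends to every field of characteristic zero by the
Lefschetz principle.

\medskip

For the ordinary Schur classes $S_J(E)$, where $S_{1^i}=c_i$, Theorem
\ref{Tpos} takes a form parallel to \cite[Theorem I]{FL}. Let
$\rho=(g,g-1,\ldots,1)$.

\begin{corollary}\label{CSchur}
Let $Z\subset A$ be Hodge generic, and let $J$ be a partition of $\dim Z$.
If $J\subset\rho$, then $\int_{\Zb}S_J(E)>0$. Otherwise $S_J(E)=0$ in
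$H^\bullet(\Ab,\R)$.
\end{corollary}
\proof
The bundle $R^*$ is globally generated, so $S_J(R^*)$ is the class of an
effective cycle on $Y$. Since $\sigma_1$ is ample, this cycle is nonzero if
and only if
$$
\int_YS_J(R^*)\,\sigma_1^{N-|J|}>0\,.
$$
In the Grassmannian of $g$-planes in $\C^{2g}$, the class of $Y$ is the top
Chern class of $\Lambda^2R^*$, that is, $S_{(g-1,\ldots,1)}(R^*)$. The
complement of $(g-1,\ldots,1)$ in the $g\times g$ square is $\rho$. By the
Pieri formula, the integral is the number of standard tableaux of shape
$\rho/J$ if $J\subset\rho$, and is zero otherwise. Now apply Theorems
\ref{TMu} and \ref{Tpos}.
\qed

\begin{remark}\rm
Every $\lambda_i$ is a limit of effective classes on $\Ab$. Indeed, $E$ is
nef \cite{Kaw}, so the hyperplane class $\zeta$ on the bundle
${\bf P}(E)$ of rank one quotients is a limit of ample classes. The
pushforward of $\zeta^{g-1+i}$ is the component of degree $i$ of
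$c(E^*)^{-1}=c(E)$, namely $\lambda_i$. Thus the cone of effective classes
of codimension $i$ is not closed for $3\le i\le g-2$.
\end{remark}

\begin{remark}\rm
Let $p\nmid n$ and $2\le f\le g-3$. No positive multiple of the locus of
$p$-rank at most $f$ is the reduction of an effective cycle of
characteristic zero. Indeed, away from $n$ the moduli space has a smooth
compactification with relative normal crossing boundary \cite{FC}. So
specialization is an isomorphism in $\ell$-adic cohomology, compatible with
cycle classes and Chern classes. By (\ref{prank}), a lift would represent
a positive multiple of $\lambda_{g-f}$, contrary to Theorem \ref{Tlambda}.
\end{remark}

\section{Examples}

We begin with the Schubert expansions of some monomials, for $g$ at least
the degree.
\begin{align*}
\lambda_1\lambda_2&=2Q_3+Q_{21}\\
\lambda_1\lambda_3&=2Q_4+Q_{31}\\
\lambda_1\lambda_4&=2Q_5+Q_{41}\\
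\lambda_2\lambda_3&=2Q_5+2Q_{41}+Q_{32}\\
\lambda_1\lambda_5&=2Q_6+Q_{51}\\
\lambda_2\lambda_4&=2Q_6+2Q_{51}+Q_{42}\\
\lambda_1\lambda_2\lambda_3&=4Q_6+6Q_{51}+6Q_{42}+Q_{321}
\end{align*}
The first case of Theorem \ref{Tlambda} is $\lambda_3$ on $\cA_5$. More
generally, for $g\ge 5$, a nonzero effective class
$a\lambda_3+b\lambda_1\lambda_2$ satisfies $b>0$ and $a+2b>0$. The class
$\lambda_1\lambda_4$ is not effective for $g\ge 7$, since $Q_{32}$ is
missing. The classes $\lambda_1\lambda_5$ and $\lambda_2\lambda_4$ are not
effective for $g\ge 8$, since $Q_{321}$ is missing. In the expansion of
$\lambda_1^k\lambda_i$, every partition has a part at least $i$. So this
class is not effective whenever
$$
i+k\le\min\Bigl\{\binom i2,\ g-2\Bigr\}\,,
$$
even though $\lambda_1$ is ample on $A$.

\medskip

The closure of the locus of Jacobians is Hodge generic, because its
monodromy group is $Sp_{2g}({\bf Z})$. Faber \cite{Fa} computed its
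tautological projection in low genus. Up to a positive factor, his results
for $g=5$ and $g=6$ read
\begin{align*}
&72\lambda_1\lambda_2-48\lambda_3=96Q_3+72Q_{21}\,,\\[4pt]
&384\lambda_1\lambda_2\lambda_3-1152\lambda_2\lambda_4
+\tfrac{474048}{691}\lambda_1\lambda_5-\tfrac{248064}{691}\lambda_6\\
&\qquad=\tfrac{169344}{691}Q_6+\tfrac{474048}{691}Q_{51}
+1152Q_{42}+384Q_{321}\,.
\end{align*}
By Theorem \ref{Tpos}, the coefficients in the basis $Q_I$ are strictly
positive in every genus.

\medskip

If $Z\subset A$ is Hodge generic of dimension $d\ge g$, then
$\int_{\Zb}\lambda_g\lambda_1^{d-g}>0$. Since $\lambda_g=0$ in
$H^\bullet(A,\R)$ \cite{G}, the variety $Z$ is not compact. This is the
bound of \cite{GMST} quoted in the Introduction.

\medskip

Finally, let $g\ge 4$, and let $Z$ be a component of the locus of products
of an elliptic curve with an abelian variety of dimension $g-1$. It has
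codimension $g-1$. Locally on $Z$, the Hodge bundle is an orthogonal sum
$E'\oplus E''$ of ranks $1$ and $g-1$. The squares of the top Chern forms
of $E'$ and $E''$ vanish, as they do on the compact duals. Hence
$\omega_{\sigma_g\sigma_{g-1}}$ vanishes on $Z$. With
$k=\dim Z-2g+1\ge 0$, the nonzero effective class
$\gamma=\sigma_g\sigma_{g-1}\sigma_1^k$ therefore satisfies
$\int_{\Zb}\gamma(E)=0$. So Hodge genericity cannot be dropped from Theorem
\ref{Tpos}, and strict positivity fails in codimension $g-1$.

\end{document}
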